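\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathcal{F}}
\newcommand\C{\mathcal{C}}
\newcommand\HH{\mathcal{H}}
\newcommand\eps{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{Pathwise uniqueness for systems of non-linear stochastic heat equations with distributional flux and drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a system of $d$ stochastic heat equations on the circle with a flux term $\partial_x f(u)$, a drift $b(u)$ and a uniformly elliptic multiplicative space-time white noise $\sigma(u)\dot W$. We prove strong existence and pathwise uniqueness when $f$ and $b$ are distributions of H\"older--Besov regularity $\beta\in(-\frac12,0)$ and $\alpha>-1-\beta$. In particular, any bounded measurable flux is allowed. When $f=0$, we obtain the same conclusion for every $\alpha>-\frac32$, provided that $\sigma$ has regularity greater than $\max(1,-\alpha)$. For multiplicative noise this was known for one equation with $\alpha>-1$. An example shows that, for systems, continuous dependence on $b$ fails below $-\frac32$. The proofs rest on a Lipschitz estimate for the solution map, which we obtain by Malliavin integration by parts on two disjoint time blocks.
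\end{abstract}

\section{Introduction and main results}
Let $\T=\R/\mathbb Z$. We study the system
\begin{equation}\label{SHE}
\frac{\partial u_k}{\partial t}=\frac{\partial^2u_k}{\partial x^2}+\frac{\partial}{\partial x}f_k(u)+b_k(u)+\sum_{l=1}^d\sigma_{k,l}(u)\dot W^l,\qquad u(0,\cdot)=\varphi\in C(\T;\R^d),
\end{equation}
where $1\le k\le d$, $(t,x)\in[0,1]\times\T$, and $\dot W^1,\dots,\dot W^d$ are independent space-time white noises. The flux $f$ and the drift $b$ belong to spaces $\C^a=B^a_{\infty,\infty}(\R^d;\R^d)$ of negative index, so \eqref{SHE} is only formal. Its meaning is given in Definition \ref{def}. The matrix $\sigma$ satisfies:

\smallskip\noindent
\textbf{A1}\; $\sigma$ and $\nabla\sigma$ are bounded, and $\nabla\sigma$ is $(\gamma-1)$-H\"older continuous for some $\gamma\in(1,2)$.\\
\textbf{A2}\; $\sigma(z)$ is invertible for every $z$, and $\sigma^{-1}$ is bounded.

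\smallskip\noindent
On the flux and the drift we make one of the following two hypotheses:

\smallskip\noindent
\textbf{F}\; $f\in\C^\beta$ and $b\in\C^\alpha$, with $-\frac12<\beta<0$ and $-1-\beta<\alpha<0$.\\
\textbf{R}\; $f=0$ and $b\in\C^\alpha$, with $-\frac32<\alpha\le-1$ and $\alpha+\gamma>0$.

\smallskip
Our aim is to show that the noise makes \eqref{SHE} well posed in the strong sense. Three classical tools are missing. There is no comparison principle for systems, Girsanov's theorem does not remove $\partial_xf(u)$ or a distributional $b(u)$, and the driftless solution is not Gaussian.

Most earlier results concern $d=1$ and $f=0$. Measurable drifts were treated by Gy\"ongy and Pardoux \cite{GP} and, for multiplicative noise, by Bally, Gy\"ongy and Pardoux \cite{BGP}. For additive noise, Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} proved strong well-posedness for $\alpha>-1$ and for finite measures, and weak existence for $\alpha>-\frac32$. Butkovsky and Mytnik \cite{BM} proved uniqueness in law in the latter range. The work closest to ours is that of Dareiotis, Holland and L\^e \cite{DHL}, who obtained strong well-posedness for multiplicative noise with $d=1$, $f=0$, $\sigma\in C^4$ and $\alpha>-1$.

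Less is known in the presence of a flux. Gy\"ongy \cite{Gy} treated a locally Lipschitz $f$, and Priola \cite{Pr} proved uniqueness in law for a H\"older flux and additive noise. Recent results on H\"older drifts in Hilbert spaces can be found in \cite{ABGS,Hol}, and the second of these papers also considers Priola's equation. We are not aware of any uniqueness result, weak or strong, for systems with a discontinuous flux. Our main result is the following.

\begin{thm}\label{main}
Assume \textbf{A1}, \textbf{A2}, and either \textbf{F} or \textbf{R}.
\begin{description}
\item[(i)] Equation \eqref{SHE} has a solution adapted to the filtration generated by $W$. Every solution driven by $W$, on any filtered probability space, coincides with it.
\item[(ii)] Let $u$ and $\tilde u$ be the solutions with data $(\varphi,f,b)$ and $(\tilde\varphi,\tilde f,\tilde b)$, where the fluxes and drifts have norms at most $L$ in $\C^\beta$ and $\C^\alpha$. Then
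$$\sup_{t,x}\|u(t,x)-\tilde u(t,x)\|_{L^2(\Omega)}\le C\|\varphi-\tilde\varphi\|_\infty+C\big(\|f-\tilde f\|_{\C^\beta}+\|b-\tilde b\|_{\C^\alpha}\big)^\eps,$$
where $C$ and $\eps>0$ depend only on $d,\sigma,\alpha,\beta,\gamma$ and $L$.
\end{description}
\end{thm}

Part (ii), used with slightly smaller exponents, shows that the solutions of mollified equations converge to $u$. Hypothesis \textbf{R} includes the skew equation $d=1$, $b=c\,\delta_0$ with multiplicative noise. As in \cite{ABLM,BM,DHL}, our notion of solution contains a regularity condition on the drift part. For bounded coefficients this condition is automatic.

\begin{cor}\label{cor}
Assume \textbf{A1} and \textbf{A2}, and let $f$ and $b$ be bounded Borel functions. Then \eqref{SHE} has a continuous strong mild solution in the ordinary sense, and pathwise uniqueness holds among all continuous adapted mild solutions.
\end{cor}

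The main step is an estimate for smooth coefficients whose constant does not see their smoothness. We write $G_t$ for the heat semigroup and $\nn X_p=\sup_{x\in\T}\|X(x)\|_{L^p(\Omega)}$.

\begin{thm}\label{lip}
Assume \textbf{A1}, \textbf{A2}, and either \textbf{F} or \textbf{R}, with $f,b\in C_b^\infty$. Let $\theta\in[0,\frac12)$ under \textbf{F}, and $\theta=0$ under \textbf{R}. Let $\varphi,\psi$ be continuous $\F_0$-measurable initial conditions with $\nn{\varphi-\psi}_2<\infty$. Then
$$\nn{u^\varphi(t)-u^\psi(t)}_2\le C\,t^{-\theta}\sup_{0<r\le1}r^\theta\nn{G_r(\varphi-\psi)}_2,\qquad 0<t\le1,$$
where $C$ depends on $f$ and $b$ only through an upper bound for $\|f\|_{\C^\beta}+\|b\|_{\C^\alpha}$.
\end{thm}

For systems, the exponent $-\frac32$ in Theorem \ref{main}(ii) cannot be lowered.

\begin{prop}\label{sharp}
Let $d=2$, $\sigma=\mathrm{Id}$, $f=0$, $\varphi=0$, and let $X$ be the solution with $b=0$. Let $u^\lambda$ be the solution with drift $b^\lambda(z)=\lambda^{3/2}(\cos\lambda z_1,\sin\lambda z_1)$. As $\lambda\to\infty$, $b^\lambda\to0$ in $\C^\alpha$ for every $\alpha<-\frac32$, but
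$$u^\lambda_2(t,x)-X_2(t,x)-c_\lambda t\longrightarrow0\quad\text{in }L^2(\Omega)$$
for some constants $c_\lambda$ bounded away from $0$ and $\infty$.
\end{prop}

We make no claim of optimality for $\beta=-\frac12$, or for $\alpha=-\frac32$ when $d=1$.

Let us describe the method. To study local times, Boufoussi and Nachit \cite{BN} integrate by parts separately on disjoint time blocks. Adaptedness makes the resulting Malliavin matrix block triangular, so each block contributes a factor governed by its own length. This gives a local nondeterminism property for a non-Gaussian solution. We apply this idea to the linearised equation, and we give two blocks different tasks. Let $w$ be the derivative of $u$ in the initial condition, and let $g_\lambda$ be the part of $f$ or $b$ at frequency $\lambda$. With $\E_s=\E[\,\cdot\,|\F_s]$, we have
$$\E_{r-\ell}\big[\nabla g_\lambda(u(r,y))\,w(r,y)\big]=\E_{r-\ell}\Big[\E_{r-\delta}\big[g_\lambda(u(r,y))\big]\,M\Big],\qquad 2\delta\le\ell,$$
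where the weight $M$ lives on the early block $[r-\ell,r-\ell/2]$. That block removes the derivative from $g_\lambda$ at a cost independent of $\lambda$. On the last block $[r-\delta,r]$, with $\delta$ slightly larger than $\lambda^{-4}$, local nondeterminism makes the inner expectation small. On the early block we use the Bismut--Elworthy--Li weight \cite{EL,PZ}. Inverting a Malliavin matrix there would involve second derivatives of $u$, which we do not control.

Section 2 fixes the notation and defines solutions. Section 3 contains the estimates on time blocks. Theorem \ref{lip} is proved in Section 4, and the other results in Section 5.

We write $A\lesssim B$ for $A\le CB$. The constant may depend on $d$, $\sigma$, the various exponents and a bound for the norms of the flux and the drift in $\C^\beta$ and $\C^\alpha$. It never depends on the initial condition or on the frequency $\lambda$.

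\section{Preliminaries}
\subsection{Besov spaces}
Fix an even $\chi\in C_c^\infty(\R^d)$ equal to $1$ on $\{|\xi|\le1\}$ and supported in $\{|\xi|\le2\}$. Let $g^{(n)}$ have Fourier transform $\chi(2^{-n}\xi)\hat g(\xi)$. Put $g_1=g^{(0)}$ and $g_{2^n}=g^{(n)}-g^{(n-1)}$ for $n\geq1$. Sums over $\lambda$ run over $1,2,4,\dots$, and
$$\|g\|_{\C^a}=\sup_\lambda\lambda^a\|g_\lambda\|_\infty .$$
We use the following facts \cite[Chapter 2]{BCD}. If $g\in\C^a$, then $g^{(n)}\in C_b^\infty$, $\|g^{(n)}\|_{\C^a}\lesssim\|g\|_{\C^a}$, and $g^{(n)}\to g$ in $\C^{a'}$ for $a'<a$. Moreover $\|\nabla^kg_\lambda\|_\infty\lesssim\lambda^k\|g_\lambda\|_\infty$. For $\lambda\ge2$ and each $n$,
\begin{equation}\label{bern}
g_\lambda=\Delta^nh\quad\text{for some $h\in C_b^\infty$ with}\quad\|h\|_\infty\lesssim\lambda^{-2n}\|g_\lambda\|_\infty .
\end{equation}

\subsection{Malliavin calculus}
Let $\HH=L^2([0,1]\times\T;\R^d)$, let $D$ be the Malliavin derivative with respect to $W$, and write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. We need three results from \cite{Nu}.
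\begin{description}
\item[(M1)] If $F\in\mathbb D^{1,2}$ and $\zeta\in L^2(\Omega;\HH)$ is adapted, then $\E\langle DF,\zeta\rangle_\HH=\E[F\iint\zeta\cdot dW]$.
\item[(M2)] If $F\in\mathbb D^{1,2}$, then $\operatorname{Var}F\le\E\|DF\|_\HH^2$.
\item[(M3)] Let $F\in(\mathbb D^\infty)^d$ have Malliavin matrix $\Gamma$, with $(\det\Gamma)^{-1}\in L^p$ for all $p$. Then $|\E(\Delta^nh)(F)|\le C\|h\|_\infty$ for $h\in C_b^\infty$. The constant depends only on $n$, $d$ and bounds for finitely many Sobolev norms of $F$ and moments of $(\det\Gamma)^{-1}$ \cite[Proposition 2.1.4]{Nu}.
\end{description}

\subsection{The stochastic heat equation}
Let $(\F_t)$ be a filtration for which $W$ is a white noise. The kernel of $G_t=e^{t\partial_x^2}$ on $\T$ satisfies, for $0<t\le2$,
$$\int_\T|\partial_xG_t(x,y)|\,dy\lesssim t^{-1/2},\qquad\int_\T G_t(x,y)^2dy\asymp t^{-1/2}.$$
For a field $Y$ and $m\in\{0,1\}$, set $Y_{s,t}=Y(t)-G_{t-s}Y(s)$ and
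$$I^m_{s,t}[Y](x)=\int_s^t\!\!\int_\T\partial_x^mG_{t-r}(x,y)Y(r,y)\,dy\,dr,\qquad J_{s,t}[Y](x)=\int_s^t\!\!\int_\T G_{t-r}(x,y)Y(r,y)\,W(dr,dy).$$
For adapted $Y$, possibly with values in a Hilbert space, Burkholder's inequality gives
\begin{equation}\label{bdg}
\nn{G_{t'-t}J_{s,t}[Y]}_p^2\lesssim\int_s^t(t'-r)^{-1/2}\nn{Y(r)}_p^2\,dr,\qquad p\ge2,\quad s\le t\le t'\le2 .
\end{equation}
The \emph{drift part} of a continuous adapted field $v$ is
$$K^v(t)=v(t)-G_tv(0)-J_{0,t}[\sigma(v)] .$$
Define
$$\nu=\max(-\alpha,-\beta),\ \ \rho_*=1+\beta\ \ \text{under \textbf{F}};\qquad\nu=-\alpha,\ \ \rho_*=\min(3+\alpha,\gamma)\ \ \text{under \textbf{R}}.$$
In both cases $\nu<\rho_*$.

\begin{defn}\label{def}
A solution of \eqref{SHE} is a continuous adapted field $v$ with $v(0)=\varphi$ such that:
\begin{description}
\item[(a)] for all $(t,x)$, $I^1_{0,t}[f^{(n)}(v)](x)+I^0_{0,t}[b^{(n)}(v)](x)\to K^v(t,x)$ in probability;
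\item[(b)] $\sup_{s<t}(t-s)^{-\kappa_0}\nn{K^v_{s,t}}_2<\infty$ for some $\kappa_0>(1+\nu)/4$.
\end{description}
\end{defn}
Under \textbf{R}, condition (b) holds as soon as it holds with the exponent $5/8$ used in \cite{BM}. Proposition \ref{occ} will show that the choice of approximating sequence in (a) does not matter.

For $f,b\in C_b^\infty$, we use the classical theory, which follows from Picard iteration and the kernel bounds above (see \cite{Wa,Gy} and \cite[Section 2.4]{Nu}). There is a unique mild solution $u$, that is, $K^u(t)=I^1_{0,t}[f(u)]+I^0_{0,t}[b(u)]$. It has the flow and Markov properties. Its derivative with respect to the initial condition, in a direction $h$, exists in $L^2(\Omega)$ and solves
\begin{equation}\label{lin}
w(t)=G_th+I^1_{0,t}[\nabla f(u)w]+I^0_{0,t}[\nabla b(u)w]+J_{0,t}[\nabla\sigma(u)w].
\end{equation}
The pair $(u,w)$ is Markov, and $\sup_t\nn{w(t)}_p<\infty$ if $\nn h_p<\infty$. For deterministic $\varphi$ we have $u(t,x)\in\mathbb D^{1,2}$. If $\zeta$ is adapted and bounded in every $L^p(\Omega)$, then $\langle Du,\zeta\rangle_\HH$ is the unique solution of \eqref{lin} with $G_th$ replaced by $I^0_{0,t}[\sigma(u)\zeta]$.

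We now fix the parameters. The triple $(g,m,a)$ stands for $(b,0,\alpha)$ or, under \textbf{F}, also for $(f,1,\beta)$. Choose any $\rho\in(\nu,\rho_*)$, put $\kappa=(1+\rho)/4$, and take $\eps>0$ so small that
\begin{equation}\label{eps}
20\eps<\rho-\nu,\qquad\kappa\le1-\frac m2+\frac a{4-4\eps}\quad\text{for each triple.}
\end{equation}
Then $\eps<\frac1{20}$, $\rho<\gamma$ and $\kappa<1-\frac m2$. Under \textbf{F} we have $a>-1+20\eps$. Under \textbf{R} we have $\alpha>-\frac32+10\eps$ and $\kappa>\frac12$. Finally, set
$$\delta_\lambda=\lambda^{-4+4\eps},\qquad\frac1q=\frac12+\eps,\qquad[K]_{p,[S,T]}=\sup_{S\le s<t\le T}\frac{\nn{K_{s,t}}_p}{(t-s)^\kappa},\qquad[K]_p=[K]_{p,[0,1]} .$$
Note that $\delta_\lambda^{1/2-\eps}\le\lambda^{-2+6\eps}$ and $\delta_\lambda^{-\eps}\le\lambda^{4\eps}$.

\section{Some estimates on time blocks}
The first lemma is the martingale estimate behind the stochastic sewing lemma of L\^e \cite{Le}. Time integrals are Bochner integrals in $L^p(\Omega)$.

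\begin{lem}\label{mart}
Let $p\ge2$, $\ell>0$, $\eta\in[0,\frac12]$ and $1/q_\eta=\frac12+\eta$. Let $(\xi(r))_{r\in[s,t]}$ be adapted, with $\E_{r-\ell}\xi(r)=0$ whenever $r\ge s+\ell$. Then
$$\Big\|\int_s^t\xi(r)\,dr\Big\|_p\lesssim\ell^{1/2-\eta}\Big(\int_s^t\|\xi(r)\|_p^{q_\eta}dr\Big)^{1/q_\eta}.$$
\end{lem}
\begin{proof}
Let $\xi_k$ be the integral of $\xi$ over $B_k=[s+k\ell,s+(k+1)\ell]\cap[s,t]$. For $k\ge1$ it is $\F_{s+(k+1)\ell}$-measurable and centred given $\F_{s+(k-1)\ell}$. We treat $k=0$, the odd $k$ and the even $k\ge2$ separately. Burkholder's and Minkowski's inequalities give $\|\sum\xi_k\|_p\lesssim(\sum\|\xi_k\|_p^2)^{1/2}$. Apply H\"older's inequality on each $B_k$ and use $q_\eta\le2$.
\end{proof}

Let $Y$ be an adapted field, $t-s\le\tau\le 1$ and $t\le t'\le2$. For $r\ge s+\ell$, write $Y(r)=(Y(r)-\E_{r-\ell}Y(r))+\E_{r-\ell}Y(r)$. Lemma \ref{mart} with $\eta=\eps$ and H\"older's inequality yield
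\begin{equation}\label{split}
\nn{G_{t'-t}I^m_{s,t}[Y]}_p\lesssim\Lambda\Big((\ell\wedge\tau)^{1/2-\eps}\sup_{s\le r\le t}\nn{Y(r)}_p+\tau^{1/2-\eps}\sup_{s+\ell\le r\le t}\nn{\E_{r-\ell}Y(r)}_p\Big),
\end{equation}
where $\Lambda=\|(t'-\cdot)^{-m/2}\|_{L^q(s,t)}$ and the supremum over an empty set is $0$.

We turn to the last block. The next lemma is the one-block estimate of \cite{BN}, applied to a mollification of $\sigma$ chosen according to the length of the block. Balancing an approximation error against an integration by parts is an idea used in \cite{DR}.

\begin{lem}\label{last}
Let $U$ solve \eqref{SHE} with $f=b=0$ and a deterministic initial condition. For every tempered distribution $g$ with $g_\lambda$ bounded, and every $x$,
$$|\E g_\lambda(U(\delta_\lambda,x))|\lesssim\lambda^{-\gamma+3\eps}\|g_\lambda\|_\infty .$$
\end{lem}
\begin{proof}
We may assume that $\lambda$ is large. Put $\delta=\delta_\lambda$ and $\mu=\delta^{-1/4}=\lambda^{1-\eps}$. Let $\bar\sigma$ be the convolution of $\sigma$ with an even mollifier of width $1/\mu$. Then $\bar\sigma$ is uniformly elliptic and
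$$\|\sigma-\bar\sigma\|_\infty\lesssim\mu^{-\gamma},\qquad\|\nabla^j\bar\sigma\|_\infty\lesssim\mu^{j-1}\quad(j\ge1).$$
Let $V$ solve the driftless equation with coefficient $\bar\sigma$ and the same initial condition. By \eqref{bdg} and Gronwall's lemma, $\nn{U(\delta)-V(\delta)}_2\lesssim\mu^{-\gamma}\delta^{1/4}$. Replacing $U$ by $V$ therefore costs at most $C\lambda\mu^{-1-\gamma}\|g_\lambda\|_\infty\lesssim\lambda^{-\gamma+3\eps}\|g_\lambda\|_\infty$.

The variables $V(t,x)$ belong to $\mathbb D^\infty$, with norms bounded in $(t,x)$. Their derivatives at points $z_i=(r_i,y_i)$ satisfy
\begin{equation}\label{Dk}
D^k_{z_1,\dots,z_k}V(t,x)=\sum_{i=1}^k\mathbf 1_{r_i<t}\,G_{t-r_i}(x,y_i)\,D^{k-1}_{(z_j)_{j\ne i}}[\bar\sigma(V(z_i))]+J_{0,t}\big[D^k_{z_1,\dots,z_k}\bar\sigma(V)\big](x),
\end{equation}
where we omit the coordinate indices (see \cite[Proposition 4.3]{BP}; the proof is the same on $\T$). We claim that
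\begin{equation}\label{Dkbound}
\nn{D^kV(t)}_p\lesssim\delta^{1/4}\qquad\text{for }t\le\delta,\ k\ge1,\ p\ge2,
\end{equation}
with norms taken in $\HH^{\otimes k}$. Suppose that this holds for all orders below $k$ and all $p$. By the chain rule, $D^k\bar\sigma(V)$ is $\nabla\bar\sigma(V)D^kV$ plus terms containing $\nabla^j\bar\sigma$ and $j\ge2$ derivatives of $V$ of lower order. These terms have norm $\lesssim\mu^{j-1}\delta^{j/4}=\delta^{1/4}$. In the same way $\nn{D^{k-1}\bar\sigma(V)}_p\lesssim1$. Hence \eqref{Dk} and \eqref{bdg} give
$$\nn{D^kV(t)}_p^2\lesssim\delta^{1/2}+\int_0^t(t-r)^{-1/2}\nn{D^kV(r)}_p^2\,dr,$$
and Gronwall's lemma proves \eqref{Dkbound}.

Now let $0<h\le\delta$ and restrict the first derivative to times in $[\delta-h,\delta]$. The same argument shows that this restriction has norm $\lesssim h^{1/4}$ for $t\in[\delta-h,\delta]$, and it vanishes for $t<\delta-h$. So the norm $R_h$ of the restricted stochastic integral in \eqref{Dk}, for $k=1$ and $t=\delta$, satisfies $\|R_h\|_p\lesssim h^{1/2}$. By ellipticity,
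$$\inf_{|e|=1}\|e\cdot DV(\delta,x)\|_\HH\ge ch^{1/4}-R_h .$$
Put $F=\delta^{-1/4}(V(\delta,x)-G_\delta\varphi(x))$ and take $h=\delta\epsilon^4$ with $\epsilon\in(0,1]$. Chebyshev's inequality gives $\mathbb P(\inf_{|e|=1}\|e\cdot DF\|_\HH<c\epsilon/2)\lesssim\epsilon^p$ for every $p$. Thus all moments of the inverse determinant of the Malliavin matrix of $F$ are bounded. All Sobolev norms of $F$ are bounded by \eqref{bdg} and \eqref{Dkbound}. Therefore (M3) and \eqref{bern} give
$$|\E g_\lambda(V(\delta,x))|\lesssim\delta^{-n/2}\lambda^{-2n}\|g_\lambda\|_\infty=\lambda^{-2n\eps}\|g_\lambda\|_\infty .$$
It remains to choose $n\ge1/\eps$.
\end{proof}

Following \cite{DHL}, we transfer this bound to other fields by restarting the driftless equation.

\begin{lem}\label{mean}
Let $v$ be continuous and adapted, $p\ge2$ and $\delta_\lambda\le r\le1$. Then
$$\nn{\E_{r-\delta_\lambda}g_\lambda(v(r))}_p\lesssim\big(1+[K^v]_{p,[r-\delta_\lambda,r]}\big)\lambda^{-\rho+3\eps}\|g_\lambda\|_\infty .$$
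\end{lem}
\begin{proof}
Let $s=r-\delta_\lambda$, and let $U$ be the driftless solution started from $v(s)$ at time $s$. Then $v(t)-U(t)=K^v_{s,t}+J_{s,t}[\sigma(v)-\sigma(U)]$. By \eqref{bdg} and Gronwall's lemma, $\nn{v(r)-U(r)}_p\lesssim[K^v]_{p,[s,r]}\delta_\lambda^\kappa$. Moreover $\lambda\delta_\lambda^\kappa=\lambda^{-\rho+(1+\rho)\eps}\le\lambda^{-\rho+3\eps}$. Apply Lemma \ref{last} to $U$, conditionally on $\F_s$, and recall that $\rho<\gamma$.
\end{proof}

\begin{prop}\label{occ}
Let $v$ be continuous and adapted, let $p\ge2$, and let $(m,a)$ be as above. For every $g\in C_b^\infty$ and $s<t$,
\begin{equation}\label{occ1}
\nn{I^m_{s,t}[g(v)]}_p\lesssim\|g\|_{\C^a}\big((t-s)^\kappa+[K^v]_{p,[s,t]}(t-s)^{1-m/2}\big).
\end{equation}
If $f,b\in C_b^\infty$ and $u$ is the mild solution of \eqref{SHE}, then $[K^u]_p\lesssim1$.
\end{prop}
\begin{proof}
Let $\tau=t-s$ and $\|g\|_{\C^a}\le1$. We use \eqref{split} with $Y=g_\lambda(v)$, $\ell=\delta_\lambda$ and $t'=t$, so that $\Lambda\lesssim\tau^{1/2+\eps-m/2}$. With Lemma \ref{mean}, this bounds the left side of \eqref{occ1} by a multiple of
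$$\tau^{1/2+\eps-m/2}\sum_\lambda\lambda^{-a}(\delta_\lambda\wedge\tau)^{1/2-\eps}+\big(1+[K^v]_{p,[s,t]}\big)\tau^{1-m/2}\sum_\lambda\lambda^{-a-\rho+3\eps}.$$
The second series converges by \eqref{eps}. Since $0<-a<2-6\eps$, the first one is $\lesssim\tau^{1/2-\eps+a/(4-4\eps)}$. Now \eqref{occ1} follows from \eqref{eps}.

For smooth coefficients, $[K^u]_p$ is finite because $\kappa<1-m/2$. On an interval of length $T_0$, \eqref{occ1} gives $[K^u]_{p,[S,S+T_0]}\lesssim1+T_0^c[K^u]_{p,[S,S+T_0]}$ for some $c>0$. We choose $T_0$ small, and join the intervals by means of $K_{s,t}=G_{t-r}K_{s,r}+K_{r,t}$.
\end{proof}

We can now combine the two blocks.

\begin{prop}\label{two}
Let $f,b\in C_b^\infty$, let $u$ be the mild solution, and let $w$ solve \eqref{lin} with $\nn h_2<\infty$. For each triple $(g,m,a)$ and for $2\delta_\lambda\le\ell\le r\le1$,
$$\nn{\E_{r-\ell}[\nabla g_\lambda(u(r))w(r)]}_2\lesssim\lambda^{-a-\rho+3\eps}\,\ell^{-1}\Big(\int_{r-\ell}^{r-\ell/2}\nn{w(r')}_2^2\,dr'\Big)^{1/2}.$$
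\end{prop}
\begin{proof}
Put $s=r-\ell$, $\zeta=\frac2\ell\,\sigma^{-1}(u)w\,\mathbf 1_{[s,s+\ell/2]}$ and $M=\iint\zeta\cdot dW$. We first show that
\begin{equation}\label{bel}
\E_s[\nabla g_\lambda(u(r,y))w(r,y)]=\E_s[g_\lambda(u(r,y))M].
\end{equation}
By the Markov property of $(u,w)$, we may take $s=0$ and deterministic data. The field $\min(2t/\ell,1)\,w(t)$ starts from $0$ and solves the linearised equation with source $\frac2\ell w\mathbf 1_{[0,\ell/2]}=\sigma(u)\zeta$. It is therefore equal to $\langle Du(t),\zeta\rangle_\HH$. In particular $\langle Du(r,y),\zeta\rangle_\HH=w(r,y)$, and \eqref{bel} follows from the chain rule and (M1).

The weight $M$ is $\F_{r-\delta_\lambda}$-measurable, so we may replace $g_\lambda(u(r,y))$ on the right of \eqref{bel} by its conditional expectation given $\F_{r-\delta_\lambda}$. The bounds of Lemma \ref{mean} and Proposition \ref{occ} are uniform in the initial condition. Hence the Markov property gives the almost sure bound
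$$|\E_{r-\delta_\lambda}g_\lambda(u(r,y))|\lesssim\lambda^{-a-\rho+3\eps}.$$
We conclude by It\^o's isometry for $M$ and \textbf{A2}.
\end{proof}

\section{Proof of Theorem \ref{lip}}
Let $h=\varphi-\psi$ and $H=\sup_{0<r\le1}r^\theta\nn{G_rh}_2$. We integrate along the segment from $\psi$ to $\varphi$, so it suffices to show that the solution of \eqref{lin} satisfies $\nn{w(t)}_2\lesssim t^{-\theta}H$ for any initial condition of $u$. It also suffices to do this for $t\le T_0$, where $T_0>0$ depends only on the permitted parameters. Indeed, we can then restart finitely many times with $\theta=0$.

Fix $0\le s<t\le T_0$ and a triple $(g,m,a)$. Put $\ell_j=2^{j+1}\delta_\lambda$ and $Y=\nabla g_\lambda(u)w$, and write $Y=Y^{\rm near}+Y^{\rm far}$ with
$$Y^{\rm far}(r)=\mathbf 1_{r\ge s+\ell_0}\,\E_{r-\ell_0}Y(r).$$

\subsection{The contribution of the distant past}
\begin{lem}\label{far}
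Suppose that $\nn{w(r)}_2\le Nr^{-\theta}$ for $0<r\le t$, and let $\Lambda_\theta$ be the norm of $r\mapsto(t-r)^{-m/2}r^{-\theta}$ in $L^q(s,t)$. Then
$$\nn{I^m_{s,t}[Y^{\rm far}]}_2\lesssim\lambda^{-\eps}\Lambda_\theta N .$$
\end{lem}
\begin{proof}
Since $\theta<\frac12$, the integral of $(r')^{-2\theta}$ over $[r-\ell,r]$ is $\lesssim\ell r^{-2\theta}$ for $\ell\le r$. Proposition \ref{two} thus gives
\begin{equation}\label{lag}
\nn{\E_{r-\ell}Y(r)}_2\lesssim A\,\ell^{-1/2}r^{-\theta},\qquad\ell_0\le\ell\le r,\qquad A=\lambda^{-a-\rho+3\eps}N .
\end{equation}
We decompose
$$Y^{\rm far}(r)=\sum_{j\ge0}Y_j(r)+\mathbf 1_{r\ge s+\ell_0}\E_sY(r),\qquad Y_j(r)=\E_{(r-\ell_j)\vee s}Y(r)-\E_{(r-\ell_{j+1})\vee s}Y(r).$$
The term $Y_j(r)$ vanishes for $r<s+\ell_j$. Otherwise its norm is $\lesssim A\ell_j^{-1/2}r^{-\theta}$, by \eqref{lag}. Lemma \ref{mart}, with lag $\ell_{j+1}$ and $\eta=\eps$, gives $\nn{I^m_{s,t}[Y_j]}_2\lesssim A\ell_j^{-\eps}\Lambda_\theta$. By \eqref{lag} with $\ell=r-s$ and H\"older's inequality, the last term contributes at most a multiple of
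$$A\int_{s+\ell_0}^t(t-r)^{-m/2}r^{-\theta}(r-s)^{-1/2}dr\lesssim A\ell_0^{-\eps}\Lambda_\theta .$$
The total is $\lesssim A\delta_\lambda^{-\eps}\Lambda_\theta\le\lambda^{-a-\rho+7\eps}\Lambda_\theta N$, and \eqref{eps} completes the proof.
\end{proof}

\subsection{The case of a singular flux}
Assume \textbf{F}. Take $s=0$ and $N=\sup_{t\le T_0}t^\theta\nn{w(t)}_2$, which is finite. For both values of $m$ we have $\Lambda_\theta\lesssim t^{\eps-\theta}$. Since $\nn{Y(r)}_2\lesssim\lambda^{1-a}Nr^{-\theta}$, Lemma \ref{mart} gives
$$\nn{I^m_{0,t}[Y^{\rm near}]}_2\lesssim\lambda^{1-a}\delta_\lambda^{1/2-\eps}\Lambda_\theta N\le\lambda^{-1-a+6\eps}\Lambda_\theta N\le\lambda^{-\eps}\Lambda_\theta N .$$
We add Lemma \ref{far} and sum over $\lambda$. The flux and drift terms of \eqref{lin} are then $\lesssim t^{\eps-\theta}N$. By \eqref{bdg}, the noise term is $\lesssim t^{1/4-\theta}N$. Hence $N\le H+CT_0^\eps N$, and $N\le2H$ for small $T_0$.

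\subsection{The case of a drift with $\alpha\le-1$}
Assume \textbf{R}, so that $g=b$ and $m=\theta=0$. Averaging in time is no longer enough for $Y^{\rm near}$, and we average in space as well. For this we use the Poincar\'e inequality, as is done for spatial averages in \cite{CKNP}. Let
$$N=\sup_{t\le T_0}\nn{w(t)}_2+\sup_{s<t\le T_0}(t-s)^{-1/8}\nn{w_{s,t}}_2 ,$$
which is finite because $b$ is smooth. Put $\tau=t-s$ and $\ell=\ell_0$. The times $r<s+\ell$ contribute to $I^0_{s,t}[Y^{\rm near}]$ at most a multiple of
\begin{equation}\label{n1}
\lambda^{1-\alpha}(\ell\wedge\tau)N\lesssim\lambda^{-2-\alpha+3\eps}\tau^{1/4}N .
\end{equation}

For $r\ge s+\ell$, set $r_0=r-\ell$ and $\bar u(r')=G_{r'-r_0}u(r_0)$ for $r'\ge r_0$. Define
$$Z(r)=\bar u(r)+J_{r_0,r}[\sigma(\bar u)],\qquad Y^0(r)=\nabla b_\lambda(Z(r))\,G_\ell w(r_0).$$
By Proposition \ref{occ} and the Markov property, almost surely $\E_{r_0}|K^u_{r_0,r'}(y)|^2\lesssim\ell^{2\kappa}\le\ell$ for $r'\in[r_0,r]$. Using \eqref{bdg} conditionally, we get first $\E_{r_0}|u(r',y)-\bar u(r',y)|^2\lesssim\ell^{1/2}$, and then $\E_{r_0}|u(r,y)-Z(r,y)|^2\lesssim\ell$. Now
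$$Y(r)-Y^0(r)=\nabla b_\lambda(u(r))\,w_{r_0,r}+\big(\nabla b_\lambda(u(r))-\nabla b_\lambda(Z(r))\big)G_\ell w(r_0),$$
and $G_\ell w(r_0)$ is $\F_{r_0}$-measurable. Therefore
$$\nn{Y(r)-Y^0(r)}_2\lesssim\big(\lambda^{1-\alpha}\ell^{1/8}+\lambda^{2-\alpha}\ell^{1/2}\big)N\lesssim\lambda^{1/2-\alpha+2\eps}N .$$
By Lemma \ref{mart} with $\eta=0$, the field $(Y-Y^0)-\E_{r-\ell}(Y-Y^0)$ contributes at most a multiple of
\begin{equation}\label{n2}
\lambda^{-3/2-\alpha+4\eps}\tau^{1/2}N .
\end{equation}

It remains to treat $\xi(r)=\int_\T G_{t-r}(x,y)Y^0(r,y)\,dy$, centred given $\F_{r_0}$. Conditionally on $\F_{r_0}$, this is a smooth function of a Gaussian field. Its Malliavin derivative at $(r',z)\in[r_0,r]\times\T$ is bounded by
$$C\lambda^{2-\alpha}(G_{r-r'}k)(z),\qquad k(y)=G_{t-r}(x,y)\,|G_\ell w(r_0)(y)| .$$
The heat semigroup is a contraction of $L^2(\T)$, so (M2) gives
$$\|\xi(r)-\E_{r_0}\xi(r)\|_2^2\lesssim\lambda^{4-2\alpha}\ell\;\E\|k\|_{L^2(\T)}^2\lesssim\lambda^{4-2\alpha}\ell\,(t-r)^{-1/2}N^2 .$$
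By Lemma \ref{mart} with $\eta=0$, this term contributes at most a multiple of
\begin{equation}\label{n3}
\lambda^{2-\alpha}\ell\,\tau^{1/4}N\lesssim\lambda^{-2-\alpha+4\eps}\tau^{1/4}N .
\end{equation}

The bounds \eqref{n1}--\eqref{n3} are summable in $\lambda$, since $\alpha>-\frac32+10\eps$. In Lemma \ref{far} we have $\Lambda_0=\tau^{1/2+\eps}$. Together with \eqref{bdg}, this gives $\nn{w_{s,t}}_2\lesssim\tau^{1/4}N$. Hence $N\le H+CT_0^{1/8}N$, and $N\le2H$ for small $T_0$. Theorem \ref{lip} is proved.\qed

\section{Proof of Theorem \ref{main}}
We compare an arbitrary solution with the flow of a smooth equation by a telescoping sum, as in the uniqueness arguments of Davie \cite{Da} and Shaposhnikov \cite{Sh}. Under \textbf{R}, the superlinear local error comes from a H\"older bound of exponent greater than $\frac12$, in the spirit of \cite{BM}. Under \textbf{F}, the local error is superlinear only after smoothing. This is why Theorem \ref{lip} has the weight $t^{-\theta}$.

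\subsection{Comparison with a smooth equation}
In this subsection, $v$ is a solution with coefficients $(f,b)$ such that $[K^v]_2<\infty$. We assume that $f^{(n)}\to f$ in $\C^\beta$ and $b^{(n)}\to b$ in $\C^\alpha$. Constants may depend on a bound for $[K^v]_2$. Let $\tilde f,\tilde b\in C_b^\infty$, with $\tilde f=0$ under \textbf{R}, and let $\Phi_{s,t}$ be the corresponding flow. Put
$$\mathsf d=\|f-\tilde f\|_{\C^\beta}+\|b-\tilde b\|_{\C^\alpha},\qquad\theta=\tfrac12-2\eps\ \text{ under \textbf{F}},\qquad\theta=0\ \text{ under \textbf{R}}.$$
By \eqref{occ1}, the convergence in Definition \ref{def}(a) holds in $L^2(\Omega)$, uniformly in $(t,x)$, and
\begin{equation}\label{coef}
\nn{K^v_{s,t}-I^1_{s,t}[\tilde f(v)]-I^0_{s,t}[\tilde b(v)]}_2\lesssim\mathsf d .
\end{equation}

\begin{lem}\label{local}
There is $\tau_0>0$ such that, for $\tau\le\tau_0$ and $s+\tau\le1$, the error $e(t)=v(t)-\Phi_{s,t}v(s)$ satisfies
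$$\nn{e(s+\tau)}_2\lesssim\mathsf d+\tau^{1/2},\qquad\sup_{0<r\le1}r^\theta\nn{G_re(s+\tau)}_2\lesssim\mathsf d+\tau^{1+2\eps}.$$
\end{lem}
\begin{proof}
Write $u(t)=\Phi_{s,t}v(s)$ and $E=\sup_{s\le t\le s+\tau}\nn{e(t)}_2$, which is finite. The error $e(t)$ is the sum of the quantity in \eqref{coef}, of $J_{s,t}[\sigma(v)-\sigma(u)]$, and of the terms $I^m_{s,t}[\tilde g(v)-\tilde g(u)]$.

We apply \eqref{split} to $Y=\tilde g_\lambda(v)-\tilde g_\lambda(u)$, with $\ell=\delta_\lambda$. We have $\nn{Y(r)}_2\lesssim\lambda^{-a}\min(\lambda E,1)$. The conditional expectations in \eqref{split} occur only if $\delta_\lambda\le\tau$, which forces $\lambda\ge\tau^{-1/4}$. Lemma \ref{mean}, applied to $v$ and to $u$ separately, bounds them by $C\lambda^{-a-\rho+3\eps}\le C\lambda^{-17\eps}$. Summing over $\lambda$, we get for $t\le s+\tau$ and $t\le t'\le2$
\begin{equation}\label{loc}
\nn{G_{t'-t}I^m_{s,t}[\tilde g(v)-\tilde g(u)]}_2\lesssim\Lambda\big(S+\tau^{1/2+3\eps}\big),\qquad S=\sum_\lambda\lambda^{-2-a+6\eps}\min(\lambda E,1).
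\end{equation}

Assume \textbf{R}. Then $\Lambda\le\tau^{1/2+\eps}$ and $S\lesssim E^\omega$, where $\omega=2+\alpha-6\eps\in(\frac12+4\eps,1)$. Taking $t'=t$ and using \eqref{bdg}, we obtain
$$E\lesssim\mathsf d+\tau^{1/4}E+\tau^{1/2}E^\omega+\tau^{1+4\eps}.$$
For small $\tau$, Young's inequality gives $E\lesssim\mathsf d+\tau^{1/(2-2\omega)}+\tau^{1+4\eps}\lesssim\mathsf d+\tau^{1+4\eps}$. This proves both claims.

Assume \textbf{F}. Then $S\lesssim E$. For $t'=t$ we have $\Lambda\lesssim\tau^\eps$, so $E\lesssim\mathsf d+\tau^\eps E+\tau^{1/2+4\eps}$. Thus $E\lesssim\mathsf d+\tau^{1/2+4\eps}$ for small $\tau$, which is the first claim. Next take $t=s+\tau$ and $t'=t+r$. Then $\Lambda\lesssim\tau^{1/2+\eps}(r+\tau)^{-1/2}$, and by \eqref{bdg} the noise term is $\lesssim\tau^{1/2}(r+\tau)^{-1/4}E$. It follows that
$$\nn{G_re(s+\tau)}_2\lesssim\mathsf d+\tau^{1+4\eps}(r+\tau)^{-1/2}.$$
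Since $r^\theta(r+\tau)^{-1/2}\le\tau^{-2\eps}$, the second claim follows.
\end{proof}

\begin{prop}\label{glob}
We have $\sup_{t\le1}\nn{v(t)-\Phi_{0,t}\varphi}_2\lesssim\mathsf d^{\,\eps}$.
\end{prop}
\begin{proof}
Let $0<\tau_1\le\tau_0$ and $t>0$. Put $k=\lceil t/\tau_1\rceil$, $\tau=t/k$ and $t_i=i\tau$. Then $\tau\le\tau_1$, and $\tau\ge\tau_1/2$ if $k\ge2$. By the flow property,
$$v(t)-\Phi_{0,t}\varphi=\sum_{i=1}^k\Big(\Phi_{t_i,t}v(t_i)-\Phi_{t_i,t}\Phi_{t_{i-1},t_i}v(t_{i-1})\Big).$$
By Lemma \ref{local}, the term $i=k$ has norm $\lesssim\mathsf d+\tau^{1/2}$. By Theorem \ref{lip}, applied from time $t_i$, and Lemma \ref{local}, each other term has norm $\lesssim(t-t_i)^{-\theta}(\mathsf d+\tau^{1+2\eps})$. Since $\sum_{i<k}(t-t_i)^{-\theta}\lesssim\tau^{-1}$, the sum is $\lesssim\mathsf d/\tau_1+\tau_1^{2\eps}$. Take $\tau_1=\min(\tau_0,\mathsf d^{1/2})$, or let $\tau_1\to0$ if $\mathsf d=0$.
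\end{proof}

\subsection{Existence, uniqueness and stability}
\begin{proof}[Proof of Theorem \ref{main}]
Let $u^n$ be the mild solution with coefficients $(f^{(n)},b^{(n)})$. Hypotheses \textbf{F} and \textbf{R} and the inequality $\kappa_0>(1+\nu)/4$ survive a small decrease of $\alpha$ and $\beta$. For part (i) we may therefore assume that $f^{(n)}\to f$ and $b^{(n)}\to b$ in norm.

\emph{Existence.} By Proposition \ref{occ}, $[K^{u^n}]_p\lesssim1$ for every $p$. Proposition \ref{glob}, with $v=u^{n'}$, shows that $(u^n)$ is a Cauchy sequence for $\sup_t\nn\cdot_2$. Its limit $u$ is adapted to the filtration of $W$.

The field $X=u^n-G_\cdot\varphi$ satisfies $X(0)=0$ and $\nn{X_{s,t}}_p\lesssim(t-s)^{1/4}$. Writing $X(t)=X_{s,t}+G_{t-s}X(s)$ with $s=(t-|x-x'|)^+$, we get $\|X(t,x)-X(t,x')\|_p\lesssim|x-x'|^{1/4}$. The same identity, for general $s$, then gives $\nn{X(t)-X(s)}_p\lesssim(t-s)^{1/8}$. These bounds pass to the limit, so $u$ has a continuous version by Kolmogorov's theorem.

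By \eqref{bdg}, $K^{u^n}\to K^u$. Hence $[K^u]_2\lesssim1$, which is condition (b) of Definition \ref{def}. By \eqref{occ1},
$$\nn{K^{u^n}(t)-I^1_{0,t}[f^{(k)}(u^n)]-I^0_{0,t}[b^{(k)}(u^n)]}_2\lesssim\|f^{(n)}-f^{(k)}\|_{\C^\beta}+\|b^{(n)}-b^{(k)}\|_{\C^\alpha}.$$
Letting $n\to\infty$ and then $k\to\infty$, we obtain condition (a).

\emph{Uniqueness.} Let $v$ be any solution. Choose $\rho$ so close to $\nu$ that $\kappa\le\kappa_0$. Then $[K^v]_2<\infty$, and Proposition \ref{glob} shows that $u^n\to v$. Hence $v=u$.

\emph{Stability.} We return to the original exponents. For smooth coefficients, (ii) follows from Propositions \ref{occ} and \ref{glob} and Theorem \ref{lip} with $\theta=0$. In general, we apply this to $(f^{(n)},b^{(n)})$ and $(\tilde f^{(n)},\tilde b^{(n)})$, use $\|g^{(n)}\|_{\C^a}\lesssim\|g\|_{\C^a}$, and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
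Hypothesis \textbf{F} holds with $\alpha=\beta=-\frac14$. Let $v$ be any continuous adapted field satisfying Definition \ref{def}(b), and choose $\rho$ with $\kappa\le\kappa_0$. Let $\mathsf m$ be the law of $v(r,y)$, where $r>0$. Lemma \ref{mean}, applied to all bounded $g$, gives by duality $\|\mathsf m_\lambda\|_{L^1}\lesssim\lambda^{-\rho+3\eps}$ for large $\lambda$. Hence $\mathsf m=\sum_\lambda\mathsf m_\lambda$ has a density. Since $f^{(n)}\to f$ and $b^{(n)}\to b$ boundedly and almost everywhere, dominated convergence shows that condition (a) is equivalent to
$$K^v(t)=I^1_{0,t}[f(v)]+I^0_{0,t}[b(v)].$$
Thus the solution given by Theorem \ref{main} is an ordinary mild solution. Conversely, every ordinary mild solution satisfies (b) with $\kappa_0=\frac12>\frac5{16}$, and hence also (a). Theorem \ref{main}(i) gives uniqueness.
\end{proof}

\subsection{Stability fails for $\alpha<-\frac32$}
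\begin{proof}[Proof of Proposition \ref{sharp}]
We have $\|b^\lambda\|_{\C^\alpha}\lesssim\lambda^{3/2+\alpha}$, which gives the first assertion. In this proof $\eps=\frac1{20}$ and $\delta=\lambda^{-4+4\eps}$; inequality \eqref{split} remains valid. Let $v=u_1^\lambda$, $r\ge\delta$ and $s=r-\delta$. For $r'\in[s,r]$, let $Z(r')$ solve the scalar equation without drift, started from $v(s)$ and driven by $W^1$. Then
$$v(r')-Z(r')=\lambda^{3/2}I^0_{s,r'}[\cos\lambda v]=O(\lambda^{3/2}\delta).$$
For $\psi\in\{\cos,\sin\}$, Taylor's formula gives, at the point $(r,y)$,
\begin{equation}\label{taylor}
\lambda^{3/2}\psi(\lambda v)=\lambda^{3/2}\psi(\lambda Z)+\lambda^4\psi'(\lambda Z)\,I^0_{s,r}[\cos\lambda Z]+O(\lambda^{13/2}\delta^2).
\end{equation}
The remainder tends to $0$. Given $\F_s$, the field $Z$ is Gaussian and $Z(r,y)$ has variance at least $c\delta^{1/2}$. So the conditional expectation of the first term is $O(\lambda^{3/2}e^{-c\lambda^{2\eps}})$. The second term is $O(\lambda^{4\eps})$.

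Take first $\psi=\cos$. Since $\lambda^{3/2}\delta^{1/2-\eps}\to0$, inequality \eqref{split} with $m=1$ gives $\nn{\partial_x(v-X_1)(s)}_2\lesssim\lambda^{4\eps}\le\delta^{-1/4}$. A direct computation gives $\nn{\partial_xG_{\delta/4}X_1(s)}_2\lesssim\delta^{-1/4}$. Hence, for $\delta'\in[\delta/2,\delta]$,
$$\nn{\partial_xG_{\delta'}v(s)}_2\lesssim\delta^{-1/4},\qquad\nn{\partial_x^2G_{\delta'}v(s)}_2\lesssim\delta^{-3/4}.$$
Let $\Theta$ and $\Gamma$ be the mean and the variance of $Z(r,y)-Z(r-h,y')$ given $\F_s$. The last display gives
\begin{equation}\label{phase}
\|\Theta\|_2\lesssim|y-y'|\,\delta^{-1/4}+h\,\delta^{-3/4}\qquad\text{for }h\le\delta/2 .
\end{equation}
The variance $\Gamma$ is deterministic, does not depend on $r$, depends on $y$ and $y'$ only through $y-y'$, and satisfies $h^{1/2}\lesssim\Gamma\lesssim h^{1/2}+|y-y'|$.

Now take $\psi=\sin$ and use $2\cos A\cos B=\cos(A-B)+\cos(A+B)$. The conditional covariances of $Z$ are nonnegative, so the term $\cos(A+B)$ has exponentially small conditional expectation. Thus \eqref{taylor} yields
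$$\E_s\big[\lambda^{3/2}\sin\lambda v(r,y)\big]=\frac{\lambda^4}2\int_0^\delta\!\!\int_\T G_h(y,y')\,e^{-\lambda^2\Gamma/2}\cos(\lambda\Theta)\,dy'dh+o(1).$$
Let $c_\lambda$ be the first term on the right with the factor $\cos(\lambda\Theta)$ removed. The lower bound on $\Gamma$ gives $c_\lambda\lesssim1$. Restricting the integral to $h\le\lambda^{-4}$ and $|y-y'|\le\lambda^{-2}$ gives $c_\lambda\gtrsim1$. The range $h>\delta/2$ is exponentially small, and by \eqref{phase} the removal of the cosine costs in $L^2(\Omega)$ at most a multiple of
$$\lambda^4\int_0^{\delta/2}e^{-c\lambda^2h^{1/2}}\lambda h^{1/2}\delta^{-1/4}\,dh+o(1)\lesssim\lambda^{-\eps}+o(1).$$
Therefore $Y=\lambda^{3/2}\sin\lambda v-c_\lambda$ satisfies $\sup_{r\ge\delta}\nn{\E_{r-\delta}Y(r)}_2\to0$. By \eqref{split},
$$u_2^\lambda(t)-X_2(t)-c_\lambda t=I^0_{0,t}[Y]\longrightarrow0\quad\text{in }L^2(\Omega).\qedhere$$
\end{proof}

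\end{document}
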